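\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\ff}{\mathsf f}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{\textbf{The stochastic heat equation in a white noise potential: dynamics of the continuum directed polymer}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
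\maketitle

\begin{abstract}
We consider the stochastic heat equation on the circle whose drift is the height derivative of a frozen white noise in position and height. This is the quenched Edwards--Wilkinson equation at positive temperature, and formally the Langevin dynamics of the continuum directed random polymer. The drift scales like a distribution of regularity $-\frac52$, whereas the known uniqueness theory stops at $-\frac32$. For a class of mollifications of the potential, we prove that the solutions converge in law, in probability with respect to the disorder. This holds for every disorder strength, every driving force and every continuous initial condition, with no counterterm and no time change. The limit is determined by the gradient Dirichlet form of the polymer measure, which we show to be closable.

The main estimate compares the drift with a tamed finite-difference expression, through a dyadic refinement in space.
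\end{abstract}

\noindent\textit{\textbf{Keywords and phrases:} Regularisation by noise, singular SPDEs, directed polymers, Dirichlet forms.}

\medskip
\noindent\textbf{MSC2020 subject classification:} 60H15, 60H17, 60H50, 60K37, 60J46.

\section{Introduction}

An elastic line moving through a random medium is a standard model for domain walls and flux lines in disordered materials, see \cite{HH,CGL}. At positive temperature, its height solves the quenched Edwards--Wilkinson equation
\begin{equation}\label{eq:spde}
\partial_t u_t(x)=\tfrac12\partial_x^2u_t(x)+\tfrac\beta2\,\partial_aV(x,u_t(x))+\ff+\xi,\qquad (t,x)\in(0,1]\times\T .
\end{equation}
Here $\T=\R/\mathbb Z$, $\xi$ is a space-time white noise, $\ff\in\R$ is a driving force, $\beta\in\R$, and $V(x,a)$ is a frozen random potential independent of $\xi$. We are interested in the case where $V$ is a white noise on $\T\times\R$. The equilibrium measure is then the continuum directed random polymer, whose free energy solves the KPZ equation. Alberts, Khanin and Quastel \cite{AKQ} constructed this measure and showed that it is singular with respect to Wiener measure. Delarue and Diel \cite{DD} described it as a diffusion in the variable $x$.

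Much less is known about the evolution in $t$. Bakhtin and Chen \cite{BC} studied it for discrete $x$ and smooth potentials. Matsuda and Yi \cite{MY} considered the equation without thermal noise, for a disorder that is white in $x$ and coloured in $a$. To our knowledge, it has remained open whether \eqref{eq:spde} has a meaning when $V$ is white in both variables. Convergence of the equilibrium measures does not answer this question, since the barriers created at small scales could slow the line down or freeze it.

For a drift $b(u)$ with $b$ in the Besov space $\mathcal B^\gamma_{\infty,\infty}(\R)$, there is a well-developed theory based on the Stochastic Sewing Lemma \cite{Le}. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} proved strong well-posedness for $\gamma>-1$ and for finite measures, which includes the skew equation of \cite{BZ} (see also \cite{LLZ}). Butkovsky and Mytnik \cite{BM} proved weak uniqueness for $\gamma>-3/2$. Gouden\`ege, Haress and Richard \cite{GHR} obtained rates for a tamed finite-difference scheme. Abstract results such as \cite{DFPR,ABGS} require a drift with values in $L^2(\T)$. None of these applies to \eqref{eq:spde}, whose drift is a distribution in $x$ as well. Moreover, zooming in to the spatial scale $\ell$ multiplies $\beta$ by $\ell^{1/4}$, and a drift of regularity $\gamma$ by $\ell^{(3+\gamma)/2}$, so that \eqref{eq:spde} corresponds to $\gamma=-5/2$.

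\smallskip
In this paper we construct the dynamics \eqref{eq:spde} as the limit of the equations with a mollified potential, see Theorem~\ref{thm:main}. The limit does not depend on the mollifier, and the thermal noise keeps its full strength.

\smallskip
Our main estimate resembles that of \cite{GHR}, which tames the drift at a scale tied to a parabolic grid. The taming error is measured in a weak norm, the large strong norm of the tamed drift is compensated by the small step, and the two contributions are balanced. Here we replace the drift, tested against a smooth function, by a finite-difference expression on a grid of mesh $\ell$. This expression has $L^2$ norm of order $\ell^{-3/4}$, and the error is of order $\ell^{1/4}$ in the dual of the Dirichlet norm. At equilibrium, the drift integrated over $[s,t]$ is therefore bounded by
\begin{equation}\label{eq:balance}
\ell^{\frac14}(t-s)^{\frac12}+\ell^{-\frac34}(t-s),\qquad\text{which is of order }(t-s)^{\frac58}\text{ for }\ell^2=t-s .
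\end{equation}
As in \cite{GHR}, what matters is that the exponent exceeds $1/2$. Sewing in time around the Ornstein--Uhlenbeck process requires $\gamma>-3/2$, so we do the dyadic refinement in space instead. We move the line at the grid points and let the successive midpoints follow, keeping their conditional quantiles fixed.

Two further arguments complete the proof. First, after averaging over $V$, each tamed Dirichlet form is a mixture of restrictions of the limiting form, which gives the convergence of resolvents. Second, the comparison principle and the invariance of $V$ under height shifts allow us to start from any continuous profile.

Several tools are borrowed. The description of the polymer as a random shift of $V$, and the use of convexity, come from Gaussian multiplicative chaos \cite{Kah,Sha,QRV}. The quantile map is Rosenblatt's \cite{Ros}. Wronskians of partition functions were expressed through non-intersecting paths in \cite{OW}, following \cite{KM}. The shift invariance is a case of the statistical symmetry of \cite{SVBO}. Convergence of Dirichlet forms was used for the skew equation in \cite{BZ}, and closability for another singular path measure, the three-dimensional Edwards measure, was proved in \cite{AKLN}.

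\paragraph{Organisation of the paper.}
Section~\ref{sec:frame} contains the setting and the main results. They are proved in Section~\ref{sec:conv}, assuming a regularisation estimate which is the subject of Section~\ref{sec:reg}. Appendix~\ref{app} collects Gaussian estimates, the construction of the polymer measure and a classical fact on gradient equations.

\section{Framework and results}\label{sec:frame}

\subsection{Notations and definitions}

\begin{itemize}
\item $\langle\cdot,\cdot\rangle$ and $|\cdot|_2$ are the scalar product and the norm of $L^2(\T)$ or $L^2(\T\times\R)$. The real trigonometric basis of $L^2(\T)$ is $(e_j)_{j\ge0}$, with $e_0=1$. The centred Gaussian density of variance $t$ is $g_t$.

\item We set $E=C(\T)$, $\bar u=\langle u,1\rangle$ and $E_M=\{u\in E:|\bar u|\le M\}$. A function on $E$ is \emph{confined} if it is bounded, Borel and vanishes outside some $E_M$. For $u\in E$, let $\delta_u(\phi)=\int_\T\phi(x,u(x))\,dx$.

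\item $\PP$ is the law of the white noise $V$ on the space of distributions on $\T\times\R$, and $\EE$ is its expectation. Expectations over paths are written $\bE$.

\item The loop measure is the image of $da\otimes\mathrm{Law}(B)$ under $(a,B)\mapsto a+B$, where $B$ is a standard Brownian bridge. We write $\m$ for the loop measure weighted by $e^{2\ff\bar u}$. It is reversible for \eqref{eq:spde} when $\beta=0$, and $\m(E_M)\le Ce^{CM}$.

\item $\cA_M$ is the set of functions
\begin{equation}\label{eq:cyl}
G(V,u)=\mathsf g\big(V(\phi_1),\dots,V(\phi_k),\langle u,e_0\rangle,\dots,\langle u,e_j\rangle\big)
\end{equation}
that vanish for $u\notin E_M$, where $\phi_i\in C_c^\infty(\T\times\R)$ and $\mathsf g$ is smooth and bounded with all its derivatives. The algebra $\bigcup_M\cA_M$ is denoted by $\cA$. We write $DG\in L^2(\T)$ for the gradient in $u$, and $D_hG=\langle DG,h\rangle$. The letter $\Phi$ stands for a function of $V$ alone of the form \eqref{eq:cyl}.

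\item $\cC$ consists of the elements of $\cA$ that do not depend on $V$. We fix a countable set $\cC_0\subset\cC$ such that each $G\in\cC\cap\cA_M$ is, together with its gradient, a bounded pointwise limit of elements of $\cC_0\cap\cA_{M+1}$.

\item Constants $C$ may depend on $\beta$, $\ff$, the mollifier and the fixed data of each statement. They never depend on a regularisation scale.
\end{itemize}

\subsection{Definition of the approximations and the polymer measure}

Let $\rho$ be a smooth probability density supported in $[-\frac14,\frac14]^2$ and even in each variable. For $\e\in(0,1]$, set $\rho_\e(x,a)=(\eta\e)^{-1}\rho(x/\eta,a/\e)$, where $\eta=\eta(\e)$ satisfies
\begin{equation}\label{eq:H}
0<\eta\le\e^7.\tag{H}
\end{equation}
With $V^\e=\rho_\e*V$, the \emph{mollified equation} is
\begin{equation}\label{eq:moll}
\partial_tu^\e=\tfrac12\partial_x^2u^\e+\tfrac\beta2\,\partial_aV^\e(x,u^\e)+\ff+\xi .
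\end{equation}
For almost every $V$, its drift is smooth and grows at most linearly. It thus has a unique global mild solution from each initial condition in $E$.

We also use a tamed version. Fix $\chi\in C_c^\infty(\R,[0,1])$ equal to $1$ on $[-1,1]$, write $\chi_\e(a)=\chi(\e a)$, and define
\[
T_\e\phi=\rho_\e*(\chi_\e\phi),\qquad k^\e_u=\chi_\e\,(\rho_\e*\delta_u),\qquad S^\e(V,u)=\beta V(k_u^\e)-\tfrac{\beta^2}2|k^\e_u|_2^2 .
\]
Then $T_\e$ is a contraction of $L^2(\T\times\R)$ and $\langle k_u^\e,\phi\rangle=\delta_u(T_\e\phi)$. For fixed $V$, the function $S^\e$ is bounded on $L^2(\T)$, with a bounded Lipschitz gradient. By Lemma~\ref{lem:classical}, the \emph{tamed equation}
\begin{equation}\label{eq:tamed}
\partial_t\tilde u^\e=\tfrac12\partial_x^2\tilde u^\e+\tfrac12DS^\e(V,\tilde u^\e)+\ff+\xi
\end{equation}
is reversible for $\mu_V^\e=e^{S^\e(V,\cdot)}\m$, and its semigroup $P_t^{\e,V}$ is associated with the closure of
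\begin{equation}\label{eq:form}
\cE_V^\e(G)=\frac12\int|DG|_2^2\,d\mu_V^\e,\qquad G\in\cC .
\end{equation}

Put $k_u^0=\delta_u$. For $\e\in[0,1]$, let $Q^\e$ be the image of $\PP\otimes\m$ under $(V,u)\mapsto(V+\beta k_u^\e,u)$. Let $(\cdot,\cdot)_\e$ and $\|\cdot\|_\e$ be the scalar product and the norm of $L^2(Q^\e)$. The second marginal of $Q^\e$ is $\m$. For $\e>0$, the Cameron--Martin formula gives $Q^\e(dV,du)=\PP(dV)\mu_V^\e(du)$.

\begin{lemma}\label{lem:polymer}
There is a random measure $\mu_V^0$ on $E$ such that $Q^0(dV,du)=\PP(dV)\mu_V^0(du)$. If $F$ is confined, then $\mu_V^\e(F)\to\mu_V^0(F)$ in $L^2(\PP)$ as $\e\to0$. If also $F\ge0$ and $\m(F)>0$, then $\mu_V^0(F)>0$ almost surely.
\end{lemma}

For $\ff=0$, the measure $\mu^0_V$ is the periodic version of the continuum directed random polymer. Lemma~\ref{lem:polymer} is essentially known \cite{AKQ,Sha,QRV}, and a proof is included in Appendix~\ref{app}.

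\subsection{Main results}

\begin{theorem}\label{thm:clos}
Let $\beta,\ff\in\R$. For almost every $V$, the form $\cE^0_V$ given by \eqref{eq:form} is closable in $L^2(\mu_V^0)$.
\end{theorem}

Let $P^{0,V}_t$ be the semigroup of the closure. For fixed $V$, let $\bP_\psi^{\e,V}$ be the law on $\mathcal X=C([0,1]\times\T)$ of the solution of \eqref{eq:moll} started from $\psi\in E$. For a confined $F\ge0$ with $\m(F)>0$, let $\bP_F^{\e,V}$ be its law when the initial distribution is $F\mu_V^\e/\mu_V^\e(F)$. For a probability measure $\nu$ on $[0,1]\times\T$, let $d_\nu$ be the Wasserstein distance between laws on $L^1(\nu)$ for the cost $1\wedge\|u-u'\|_{L^1(\nu)}$.

\begin{theorem}\label{thm:main}
Let $\beta,\ff\in\R$, and assume \eqref{eq:H}.
\begin{enumerate}
\item[(a)] \underline{Initial laws with a density}: Let $F$ be as above. As $\e\to0$, the law $\bP_F^{\e,V}$ converges weakly on $\mathcal X$, in $\PP$-probability. The limit $\bP_F^V$ is the law of the Markov process with semigroup $P_t^{0,V}$ and initial distribution $F\mu_V^0/\mu_V^0(F)$.

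\item[(b)] \underline{The strength of the noise}: Let $h\in C^\infty(\T)$ and $t\in[0,1]$. For almost every $V$, $\bP^V_F$-almost surely,
\[
\lim_{n\to\infty}\sum_{0\le i<2^nt}\langle u_{(i+1)2^{-n}}-u_{i2^{-n}},h\rangle^2=t\,|h|_2^2 .
\]

\item[(c)] \underline{Deterministic initial conditions}: For every $\psi\in E$ and every $\nu$, there is a random law $\bP_\psi^V$ on $L^1(\nu)$ such that $\EE\, d_\nu(\bP_\psi^{\e,V},\bP_\psi^V)\to0$. It is characterised by
\begin{equation}\label{eq:ball}
\EE\, d_\nu(\bP_\psi^V,\bP^V_{F_\delta})\le2\delta\quad\text{for all }\delta>0,\qquad\text{where }F_\delta(u)=\one_{\|u-\psi\|_\infty\le\delta}.
\end{equation}
\end{enumerate}
In particular, the limits depend neither on $\rho$ nor on the choice of $\eta$.
\end{theorem}

Taking $\nu$ with finite support in (c) gives the convergence of all finite-dimensional distributions of the field $u^\e$. Other choices give convergence in $L^1(\T)$ at a fixed time, or in $L^1([0,1]\times\T)$.

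\subsection{Discussion on the scope of the results}

Condition \eqref{eq:H} says that the potential is nearly white in $x$ at each stage, as is customary in the physics literature. It is used only to remove the Wick term of $S^\e$. For the tamed equation \eqref{eq:tamed}, the proof of (a) works for any $\eta\to0$.

The convergence is in law, and we do not prove that the limit is a function of $(V,\xi)$. For a deterministic initial condition, we obtain neither uniform convergence nor the Markov property. These questions are left open, as is the case $\eta=\e^2$ for \eqref{eq:moll}.

\section{Convergence of the mollified equations}\label{sec:conv}

\subsection{Organisation of the proofs of the main results}

The following regularisation estimate is proved in Section~\ref{sec:reg}.

\begin{proposition}\label{prop:reg}
Let $h\in C^\infty(\T)$ and $M\ge1$. There is a constant $C$ such that for all $\e\in[0,1]$, $\ell\in(0,1]$ and $G\in\cA_M$,
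\begin{equation}\label{eq:reg}
\Big|\int D_hG\,dQ^\e\Big|\le C\big(\ell^{\frac14}\|DG\|_\e+\ell^{-\frac34}\|G\|_\e\big).
\end{equation}
\end{proposition}

The second ingredient expresses $Q^\e$ through $Q^0$. For $G$ as in \eqref{eq:cyl} and $z\in\R^k$, define $G_z$ by replacing each $V(\phi_i)$ with $V(T_\e\phi_i)+z_i$. This operation preserves $\cA_M$ and commutes with products and with $D$. Let $\cN_\e$ be the centred Gaussian law on $\R^k$ with covariance $\langle\phi_i,\phi_j\rangle-\langle T_\e\phi_i,T_\e\phi_j\rangle$. This matrix is nonnegative because $T_\e$ is a contraction.

\begin{lemma}\label{lem:mix}
For $G\in\cA$ and $F$ bounded and Borel on $E$,
\[
\int FG\,dQ^\e=\iint FG_z\,dQ^0\,\cN_\e(dz),\qquad\text{and}\qquad\lim_{\e\to0}\int\|G_z-G\|_0^2\,\cN_\e(dz)=0 .
\]
In particular, $\int FG\,dQ^\e\to\int FG\,dQ^0$.
\end{lemma}

\begin{proof}
Condition on $u$. The vector $(V(\phi_i))_i$ under $Q^\e$ and the vector $(V(T_\e\phi_i)+z_i)_i$ under $Q^0\otimes\cN_\e$ are both Gaussian, with mean $(\beta\delta_u(T_\e\phi_i))_i$ and covariance $\langle\phi_i,\phi_j\rangle$. This gives the identity. For the limit, use
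\[
|G_z-G|\le C\one_{E_M}(u)\sum_i|V(T_\e\phi_i-\phi_i)+z_i|
\]
and the fact that $T_\e\phi_i\to\phi_i$ uniformly and in $L^2$.
\end{proof}

We deduce Theorem~\ref{thm:clos} from Proposition~\ref{prop:reg}, then the convergence of semigroups from Lemma~\ref{lem:mix}, and finally Theorem~\ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:clos}}

Fix integers $j\ge0$ and $M\ge2$. By \eqref{eq:reg} with $\ell=2^{-n}$ and the Hahn--Banach theorem, there are $A_n\in L^2(Q^0;L^2(\T))$ and $B_n\in L^2(Q^0)$ such that $\|A_n\|_0\le C2^{-n/4}$ and
\[
\int D_{e_j}G\,dQ^0=\int\big(\langle A_n,DG\rangle+B_nG\big)\,dQ^0,\qquad G\in\cA_M .
\]
Apply this to products $\Phi(V)G(u)$ with $G\in\cC_0\cap\cA_M$. It follows that, for almost every $V$ and all $j,M,n$, the same identity holds with $\mu_V^0$ in place of $Q^0$, for every $G\in\cC\cap\cA_{M-1}$. We may also assume that $\mu_V^0(E_M)<\infty$, that $B_n\in L^2(\mu_V^0)$, and that $\sum_n\int|A_n|_2^2\,d\mu_V^0<\infty$.

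Fix such a $V$. Let $G_i\in\cC$ satisfy $G_i\to0$ and $DG_i\to\Xi$ in $L^2(\mu_V^0)$, and let $\varphi\in\cC$. Applying the identity to $\varphi G_i$, with $M$ large, and letting $i\to\infty$ gives
\[
\int\varphi\,\langle\Xi,e_j\rangle\,d\mu_V^0=\int\varphi\,\langle\Xi,A_n\rangle\,d\mu_V^0 .
\]
The right-hand side tends to $0$ as $n\to\infty$. Since $\cC$ is dense in $L^2(\mu^0_V)$, we get $\Xi=0$. \qed

\subsection{Convergence of the semigroups}

For $\e\in[0,1]$, let $P_t^\e$ act on $L^2(Q^\e)$ by applying $P_t^{\e,V}$ for each $V$, and let $R_\lambda^\e$ be its resolvent. Measurability in $V$ holds because each resolvent is the limit of its Galerkin approximations along $\cC_0$. The associated form is $\cE^\e(G)=\EE\,\cE_V^\e(G(V,\cdot))$.

The algebra $\cA$ is a core for $\cE^\e$. Indeed, suppose that $G$ is orthogonal, for $\cE^\e+\|\cdot\|_\e^2$, to every product $\Phi(V)\varphi(u)$ with $\varphi\in\cC_0$. Then $G(V,\cdot)$ is almost surely orthogonal to $\cC_0$ in the domain of $\cE^\e_V$, so $G=0$. Hence, setting
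\[
J_\lambda^\e(F,G)=\int\big(2FG-\lambda G^2-\tfrac12|DG|_2^2\big)\,dQ^\e ,
\]
we have, for $F\in L^2(Q^\e)$,
\begin{equation}\label{eq:var}
(F,R_\lambda^\e F)_\e=\sup_{G\in\cA}J^\e_\lambda(F,G),\qquad
(F,R_\lambda^\e F)_\e-J^\e_\lambda(F,G)=\lambda\|G-R^\e_\lambda F\|_\e^2+\cE^\e(G-R^\e_\lambda F).
\end{equation}

\begin{proposition}\label{prop:fdd}
Let $0\le t_1<\dots<t_k\le1$ and $G_1,\dots,G_k\in\cC$, and set
\[
\Psi^\e=P^\e_{t_1}\big(G_1P^\e_{t_2-t_1}(G_2\cdots P^\e_{t_k-t_{k-1}}G_k)\big).
\]
Then $\mu_V^\e(F\Psi^\e)\to\mu_V^0(F\Psi^0)$ in $L^1(\PP)$ for every confined $F$.
\end{proposition}

\begin{proof}
We use strong convergence in varying Hilbert spaces, as in \cite{KS}. For $H^\e\in L^2(Q^\e)$, write $H^\e\rightsquigarrow H^0$ if
\[
\inf_{G\in\cA}\Big(\|H^0-G\|_0+\limsup_{\e\to0}\|H^\e-G\|_\e\Big)=0 .
\]
This relation is linear and stable under multiplication by elements of $\cA$.

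Let $H,G\in\cA$, written with a common list of test functions $\phi_i$. By Lemma~\ref{lem:mix} and \eqref{eq:var},
\[
J_1^\e(H,G)=\int J_1^0(H_z,G_z)\,\cN_\e(dz)\le\int(H_z,R_1^0H_z)_0\,\cN_\e(dz).
\]
The last integral only involves the test functions of $H$, so it does not depend on $G$. By Lemma~\ref{lem:mix}, it converges to $(H,R_1^0H)_0$. Taking the supremum over $G$ gives
\[
\limsup_{\e\to0}\,(H,R_1^\e H)_\e\le(H,R_1^0H)_0 .
\]
Moreover $J_1^\e(H,G)\to J_1^0(H,G)$ for each $G\in\cA$. The second identity in \eqref{eq:var} thus yields
\[
\limsup_{\e\to0}\|G-R_1^\e H\|_\e^2\le\|G-R_1^0H\|_0^2+\cE^0(G-R_1^0H).
\]
Since $\cA$ is a core for $\cE^0$, we obtain $R_1^\e H\rightsquigarrow R_1^0H$.

The operators $R_1^\e$ are contractions, so they preserve $\rightsquigarrow$, and so do polynomials in $R_1^\e$. Now $P_t^\e$ is the image of $R_1^\e$ under the function $r\mapsto e^{-t(1/r-1)}$, which extends continuously to $[0,1]$. By the Weierstrass and spectral theorems, $P^\e_t$ preserves $\rightsquigarrow$ too. Therefore $\Psi^\e\rightsquigarrow\Psi^0$.

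Finite sums of products $\Phi(V)\varphi(u)$, $\varphi\in\cC$, are dense in $L^2(Q^0)$, and $\|\cdot\|_\e\to\|\cdot\|_0$ on $\cA$. So the infimum defining $\rightsquigarrow$ may be restricted to such sums $G$. For them, $\mu_V^\e(FG)\to\mu_V^0(FG)$ in $L^1(\PP)$ by Lemma~\ref{lem:polymer}. We conclude with the bound $\EE|\mu_V^\e(F(\Psi^\e-G))|\le\|F\|_{L^2(\m)}\|\Psi^\e-G\|_\e$, valid for $\e\in[0,1]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For $\e>0$, let $\bQ^\e$ be the $\sigma$-finite measure under which $(V,u_0)$ has distribution $Q^\e$ and $u$ solves \eqref{eq:tamed}. It is stationary and invariant under time reversal, and each $u_t$ has distribution $\m$. Let $\mathcal X_M=\{u\in\mathcal X:\sup_t|\bar u_t|<M\}$. For $h\in C^\infty(\T)$, set
\begin{equation}\label{eq:mart}
\mathfrak b^\e_h=\tfrac12\langle u,h''\rangle+\tfrac12D_hS^\e+\ff\bar h,\qquad
W^h_t=\langle u_t-u_0,h\rangle-\int_0^t\mathfrak b_h^\e(V,u_r)\,dr .
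\end{equation}
Given $(V,u_0)$, the process $W^h$ is a Brownian motion of variance $|h|_2^2$.

\subsubsection{Proof of (a)}

\paragraph{Tightness.}
Let $\widehat W^h$ be defined like $W^h$, from the reversed path $(u_{1-t})$. It is a Brownian motion given $(V,u_1)$, and we have the Lyons--Zheng decomposition \cite{LZ}
\begin{equation}\label{eq:LZ}
2\langle u_t-u_s,h\rangle=(W^h_t-W^h_s)-(\widehat W^h_{1-s}-\widehat W^h_{1-t}).
\end{equation}
With $h=1$, this gives
\[
\bQ^\e\big(u_0\in E_M,\ M+j<|\bar u_1|\le M+j+1\big)\le4\,\m(E_{M+j+1})\,e^{-j^2/2},
\]
which is summable in $j$. When $\bar u_0$ and $\bar u_1$ are both bounded, \eqref{eq:LZ} controls $\sup_t|\bar u_t|$ by two Brownian maxima. Hence, for each $M$,
\begin{equation}\label{eq:confine}
\lim_{M'\to\infty}\ \sup_\e\ \bQ^\e(u_0\in E_M,\ u\notin\mathcal X_{M'})=0 .
\end{equation}
For $p\ge2$, stationarity and \eqref{eq:LZ} give
\[
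\int_{\mathcal X_M}|u_t(x)-u_t(y)|^p\,d\bQ^\e\le C|x-y|^{p/2},\qquad
\int_{\mathcal X_M}|\langle u_t-u_s,h\rangle|^p\,d\bQ^\e\le C|h|_2^p|t-s|^{p/2}.
\]
The second bound extends to $h\in L^2(\T)$. Take $h=r^{-1}\one_{[x,x+r]}$ with $r=|t-s|^{1/2}$ and combine the two bounds. This gives $\int_{\mathcal X_M}|u_t(x)-u_s(x)|^p\,d\bQ^\e\le C|t-s|^{p/4}$.

Let $\pi_V^\e$ be the finite measure on $\mathcal X$ obtained by running \eqref{eq:tamed} from $F\mu_V^\e$. Its mean $\EE\pi_V^\e$ is the distribution of $u$ under $F(u_0)\bQ^\e$, and has mass $\m(F)$. By \eqref{eq:confine} and Kolmogorov's criterion, these means are tight. The laws of the random measures $\pi^\e_V$ are therefore tight.

\paragraph{Convergence for the tamed equation.}
The functions $\prod_iG_i(u_{t_i})$, with $G_i\in\cC_0$ and rational $t_i$, form a countable family that separates finite measures on $\mathcal X$. By Proposition~\ref{prop:fdd}, their integrals against $\pi^\e_V$ converge in probability. So every limit in law of $(\pi_V^\e,\pi_V^{\e'})$, as $\e,\e'\to0$, is carried by the diagonal. Thus $\pi_V^\e$ is Cauchy in probability, and converges to some $\pi_V^0$. By Proposition~\ref{prop:fdd}, density and continuity in time, the finite-dimensional marginals of $\pi^0_V$ are given by $F\mu_V^0$ and $P^{0,V}_t$. By Lemma~\ref{lem:polymer}, the normalised measures converge to $\bP_F^V:=\pi_V^0/\mu_V^0(F)$.

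\paragraph{Removal of the taming.}
Let $K_\e=\rho_\e*\rho_\e$. If $\|u\|_\infty\le M$ and $1/\e\ge M+1$, then
\[
DS^\e(V,u)(x)=\beta\,\partial_aV^\e(x,u(x))-\beta^2c^\e_u(x),\qquad c^\e_u(x)=\int_\T\partial_aK_\e(x-y,u(x)-u(y))\,dy .
\]
Since $K_\e$ is even in $a$, we have $|\partial_aK_\e(x,a)|\le C\eta^{-1}\e^{-3}|a|\one_{|x|\le\eta}$. By \eqref{eq:H},
\begin{equation}\label{eq:wick}
\int_{E_M}|c_u^\e|_2^2\,\m(du)\le C\eta\e^{-6}\le C\e .
\end{equation}
Fix $V$ and the initial condition, and stop the solutions of \eqref{eq:moll} and \eqref{eq:tamed} at the first time $\tau$ at which their supremum norm is at least $M$. By Girsanov's theorem, the entropy of the stopped law of $\tilde u^\e$ relative to that of $u^\e$ is at most
\[
\frac{\beta^4}8\,\bE\int_0^{\tau\wedge1}|c^\e_{\tilde u^\e_t}|_2^2\,dt .
\]
By stationarity and \eqref{eq:wick}, the integral of this quantity against $FQ^\e$ is at most $C\e$. By Pinsker's inequality, the total variation distance between the two unstopped laws, integrated against $FQ^\e$, is at most
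\[
C_M\sqrt\e+C\,\EE\pi_V^\e(\|u\|_\infty\ge M).
\]
Let $\e\to0$ and then $M\to\infty$, using tightness. Since $\mu_V^\e(F)$ has a positive limit in probability, (a) follows.

\subsubsection{Proof of (b)}

We first prove \eqref{eq:balance}. Choose $\varphi\in\cC$ equal to $1$ on $E_M$, and put $H=\varphi\,\mathfrak b^\e_h$. For $G\in\cA$, integration by parts gives $2(H,G)_\e=-\int D_h(\varphi G)\,dQ^\e$. By Proposition~\ref{prop:reg},
\[
|(H,G)_\e|\le C\big(\ell^{\frac14}\|DG\|_\e+\ell^{-\frac34}\|G\|_\e\big).
\]
Then \eqref{eq:var} yields $(H,R_\lambda^\e H)_\e\le C(\ell^{1/2}+\lambda^{-1}\ell^{-3/2})$. We now argue as in \cite{KV}. Write $\theta=t-s$ and choose $\ell=\theta^{1/2}$. Since $(H,P^\e_rH)_\e\ge0$,
\begin{equation}\label{eq:davie}
\int\Big|\int_s^tH(V,u_r)\,dr\Big|^2d\bQ^\e=2\int_0^\theta(\theta-r)(H,P_r^\e H)_\e\,dr\le2e\,\theta\,(H,R^\e_{1/\theta}H)_\e\le C(t-s)^{\frac54}.
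\end{equation}

Let $q_n(u)$ be the square root of the sum in (b). On $\mathcal X_M$, \eqref{eq:mart} and \eqref{eq:davie} show that $q_n(u)$ differs from the same quantity for $W^h$ by at most $C2^{-n/8}$ in $L^2(\bQ^\e)$. Therefore
\[
\EE\int_{\mathcal X_M}\big|q_n(u)-\sqrt t\,|h|_2\big|^2\,\pi_V^\e(du)\le C2^{-n/4}.
\]
Since $\mathcal X_M$ is open and $q_n$ is continuous, the same bound holds for $\pi^0_V$. Summing over $n$ and letting $M\to\infty$ proves (b).

\subsubsection{Proof of (c)}

Let $u^\pm$ solve \eqref{eq:moll} from $\psi\pm\delta$, with the same $V$ and $\xi$. The difference of two solutions solves a linear heat equation with a bounded potential, so order is preserved. In particular $u^-\le u^+$. The law of $V$ is invariant under shifts in $a$. Hence, under the joint law of $(V,\xi)$, the field $u^+$ is distributed like $u^-+2\delta$. If $\mathsf F$ is the distribution function of $u^-_t(x)$, this gives
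\[
\EE\bE\big[u^+_t(x)-u^-_t(x)\big]=\int_\R\big(\mathsf F(r)-\mathsf F(r-2\delta)\big)\,dr=2\delta .
\]
Every solution whose initial condition is within $\delta$ of $\psi$ stays between $u^-$ and $u^+$, even if this initial condition depends on $V$. Thus
\[
\EE\,d_\nu\big(\bP_\psi^{\e,V},\bP^{\e,V}_{F_\delta}\big)\le2\delta\qquad\text{for all }\e\in(0,1],\ \delta>0 .
\]
The function $F_\delta$ is confined and $\m(F_\delta)>0$. By (a), $\bP_{F_\delta}^{\e,V}$ converges to $\bP^V_{F_\delta}$ for the complete metric $\EE\,d_\nu$. Since $\delta$ is arbitrary, $\bP_\psi^{\e,V}$ is Cauchy for this metric, and its limit satisfies \eqref{eq:ball}. \qed

\section{Regularisation effect of the polymer measure, and proof of Proposition \ref{prop:reg}}\label{sec:reg}

By Lemma~\ref{lem:mix} and the Cauchy--Schwarz inequality, it is enough to treat $\e=0$. Multiplying $G$ by $e^{2\ff\bar u}$ only changes the constant, so we take $\ff=0$. We may also assume that $\ell=2^{-n}$ with $n\ge2$.

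We use an approximation that stays white in $x$. For $\sigma>0$ and a continuous curve $\omega$, let $k_\omega(x,a)=g_\sigma(a-\omega(x))$. Let $Q^{(\sigma)}$ be the image of $\PP\otimes\m$ under $(V,u)\mapsto(V+\beta k_u,u)$. By dominated convergence, $\int G\,dQ^{(\sigma)}\to\int G\,dQ^0$ for all $G\in\cA$ as $\sigma\to0$. So it suffices to prove \eqref{eq:reg} for $Q^{(\sigma)}$, with a constant independent of $\sigma$.

For a random variable $\Theta\ge0$ and $\kappa\in(0,1]$, we write $\Theta\prec\kappa$ if, for every $q\ge1$, the expectation of $e^{q\Theta/\kappa}$ is bounded by a constant depending only on $q$ and $\beta$.

\subsection{Partition functions on small intervals}

For an interval $I\subset[0,1]$, define
\[
\Lambda_I(\omega)=\exp\big(\beta V(\one_Ik_\omega)-\tfrac{\beta^2}2|I|\,g_{2\sigma}(0)\big),\qquad
Y_I(a,b)=\bE\,\Lambda_I(B),\qquad Z_I(a,b)=g_{|I|}(b-a)Y_I(a,b),
\]
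where $B$ is a Brownian bridge from $a$ to $b$ over $I$. The map $\Lambda_I$ is bounded and continuous from $C(I)$ to each $L^p(\PP)$, $p<\infty$, and the path integrals are Bochner integrals. Note that $\EE Y_I=1$.

For fixed $\sigma$, the map $Y_I:\R^2\to L^p(\PP)$ is smooth with bounded derivatives. By Sobolev embedding it has a smooth version, and the same applies to the integrals in \eqref{eq:cdf} below. By Jensen's inequality, $\log Y_I$ is bounded below by a continuous Gaussian field, so $Y_I$ is positive everywhere.

The product $\Lambda_I(\omega^1)\Lambda_I(\omega^2)$ is unchanged if the two curves are exchanged after a meeting point. The path-switching argument of \cite{KM} therefore gives, for $a_1<a_2$ and $c_1<c_2$,
\[
\det[Z_I(a_i,c_j)]=\det[g_{|I|}(c_j-a_i)]\;\bE\big[\Lambda_I(B^1)\Lambda_I(B^2)\,\big|\,B^1<B^2\big],
\]
where the $B^i$ are independent bridges from $a_i$ to $c_i$. Under the conditioning, $(B^1+B^2)/2$ is a Brownian bridge with variance parameter $1/2$, and $(B^2-B^1)/\sqrt2$ is an independent Bessel bridge of dimension three. Divide by $a_2-a_1$ and let $a_2\downarrow a_1=a$. We obtain
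\begin{equation}\label{eq:wronsk}
Z_I(a,c_1)\,\partial_aZ_I(a,c_2)-Z_I(a,c_2)\,\partial_aZ_I(a,c_1)=\frac{c_2-c_1}{|I|}\,g_{|I|}(c_1-a)\,g_{|I|}(c_2-a)\,X_I(a;c_1,c_2).
\end{equation}
Here $X_I=\bE[\Lambda_I(B^1)\Lambda_I(B^2)]$ for the limiting pair. Its Bessel bridge starts from $0$, and is thus the modulus of a three-dimensional Brownian bridge.

\begin{lemma}\label{lem:XY}
Under $\PP$, uniformly in $\sigma$ and in the endpoints, $|\log Y_I|\prec|I|^{1/4}$ and $|\log X_I|\prec|I|^{1/4}$.
\end{lemma}

\begin{proof}
We treat $X_I$. The proof for $Y_I$ is the same with one curve. Put $L(\omega,\omega')=\int_Ig_{2\sigma}(\omega-\omega')\,dx$. Let $p\ge1$ be an integer and take $p$ independent copies of $(B^1,B^2)$. Then
\[
\EE X_I^p=\bE\exp\Big(\beta^2\sum L(\omega,\omega')\Big),
\]
where the sum runs over the unordered pairs of distinct curves. There are at most $2p^2$ such pairs, and each satisfies
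\begin{equation}\label{eq:pair}
\bE\,e^{\lambda L(\omega,\omega')}\le\exp\big(4\lambda|I|^{\frac12}+\lambda^2|I|\big),\qquad\lambda\ge0 .
\end{equation}
For curves from different copies, this is Lemma~\ref{lem:bridge}, after conditioning on everything except the centre of mass of the copy containing $\omega$. For curves from the same copy, $|\omega-\omega'|$ dominates the modulus of a one-dimensional Brownian bridge. Since $g_{2\sigma}$ decreases on $\R_+$, the same lemma applies. H\"older's inequality now gives $\EE X_I^p\le\exp(Cp^2|I|^{1/2}+Cp^4|I|)$.

For negative moments, let $k=\one_I(k_{B^1}+k_{B^2})$. Since $L\ge0$, we have $X_I\ge\bE\exp(\beta V(k)-\frac{\beta^2}2|k|_2^2)$. By Lemma~\ref{lem:neg}, \eqref{eq:pair} and H\"older's inequality, $\EE X_I^{-p}\le\exp(Cp^2|I|^{1/2}+Cp^3|I|)$. Take $p=\lceil q|I|^{-1/4}\rceil$ in both bounds.
\end{proof}

\subsection{Regularity of the midpoint quantiles}

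Let $I'$ and $I''$ be the left and right halves of $I$. The Markov property gives $Z_I(a,b)=\int Z_{I'}(a,c)Z_{I''}(c,b)\,dc$. The conditional distribution function of the midpoint is
\begin{equation}\label{eq:cdf}
U_I(a,c,b)=\frac1{Z_I(a,b)}\int_{-\infty}^cZ_{I'}(a,c')Z_{I''}(c',b)\,dc' .
\end{equation}
Set $\alpha_I=-\partial_aU_I/\partial_cU_I$ and $\alpha'_I=-\partial_bU_I/\partial_cU_I$. These are the derivatives of $c$ in $a$ and in $b$ when the quantile $U_I$ is held fixed. Both equal $1/2$ when $\beta=0$.

\begin{lemma}\label{lem:alpha}
For each $(a,c,b)$, the variables $\alpha_I$ and $\alpha'_I$ are almost surely positive. Under $\PP$, uniformly in $\sigma$ and $(a,c,b)$,
\[
|\log(2\alpha_I)|+|\log(2\alpha_I')|\prec|I|^{\frac14}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal W(a;c_1,c_2)$ be the left-hand side of \eqref{eq:wronsk} for the interval $I'$. Split the integral defining $Z_I(a,b)$ at $c$ and differentiate \eqref{eq:cdf}. This gives
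\[
\alpha_I=\frac{\iint_{c_1<c<c_2}\mathcal W(a;c_1,c_2)\,Z_{I''}(c_1,b)\,Z_{I''}(c_2,b)\,dc_1dc_2}{Z_I(a,b)\,Z_{I'}(a,c)\,Z_{I''}(c,b)} .
\]
This expression equals $1/2$ when all the factors $X$ and $Y$ are replaced by $1$. Hence there is a deterministic probability measure $\vartheta$, depending on $I,a,c,b$, such that
\[
2\alpha_I=\frac{\int X_{I'}(a;c_1,c_2)\,Y_{I''}(c_1,b)\,Y_{I''}(c_2,b)\,\vartheta(dc_1,dc_2)}{Y_I(a,b)\,Y_{I'}(a,c)\,Y_{I''}(c,b)} .
\]
The property $|\log(\cdot)|\prec\kappa$ is preserved by products and quotients, by H\"older's inequality. It is preserved by averages, since $y\mapsto y^{\pm q/\kappa}$ is convex. The claim for $\alpha_I$ follows from Lemma~\ref{lem:XY}, and the claim for $\alpha'_I$ follows by reflecting $I$.
\end{proof}

\subsection{The tamed finite-difference drift}

Let $\T_j=2^{-j}\mathbb Z/\mathbb Z$. Let $\cD_j$ be the corresponding family of intervals, and $\iota_j$ the piecewise linear interpolation from $\T_j$. From now on, $Y_I$ and $Z_I$ are evaluated at the values of $u$ at the ends of $I$, and $U_I,\alpha_I,\alpha_I'$ at its values at the ends and the midpoint.

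By the Cameron--Martin formula and the Markov property, under $Q^{(\sigma)}$ the pair $(V,u|_{\T_j})$ has density
\[
\varrho_j=\sqrt{2\pi}\prod_{I\in\cD_j}Z_I
\]
with respect to the product of $\PP$ and Lebesgue measure. Let $\widehat\PP$ be the probability measure obtained by conditioning $Q^{(\sigma)}$ on $u(0)=0$. Under $\widehat\PP$, the curve $u$ is a Brownian bridge. Given $u|_{\T_j}$, the restrictions of $V$ to the strips $I\times\R$, $I\in\cD_j$, are independent, with densities $Y_I$ relative to white noise.

Let $I\in\cD_j$. Condition on $u|_{\T_j}$ for $Y_I$, and on $u|_{\T_{j+1}}$ for $\alpha_I$ and $\alpha'_I$. The relevant densities are $Y_I$ and $Y_{I'}Y_{I''}$, which are bounded in $L^2(\PP)$. By Lemmas~\ref{lem:XY} and~\ref{lem:alpha} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:hat}
|\log Y_I|+|\log(2\alpha_I)|+|\log(2\alpha_I')|\prec|I|^{\frac14}\qquad\text{under }\widehat\PP .
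\end{equation}

Fix $N>n$. We define a vector field $w=(w(x))_{x\in\T_N}$ on $\R^{\T_N}$. On the coarse grid, set
\[
w(x)=\frac{h(x)}{Y_{[x-\ell,x]}\,Y_{[x,x+\ell]}},\qquad x\in\T_n .
\]
For $j=n,\dots,N-1$ and $I=[x,y]\in\cD_j$, set $w(\frac{x+y}2)=\alpha_Iw(x)+\alpha_I'w(y)$. The tamed drift is
\[
\mathfrak d_\ell=\sum_{x\in\T_n}w(x)\,\Delta_\ell u(x),\qquad\Delta_\ell u(x)=\frac{u(x+\ell)-2u(x)+u(x-\ell)}\ell .
\]

\begin{lemma}\label{lem:field}
The following hold, with $C$ independent of $\sigma$, $n$ and $N$.
\begin{enumerate}
\item[(i)] For almost every $V$ and all $\varphi\in C_c^1(\R^{\T_N})$, $\int(w\cdot\nabla\varphi)\,\varrho_N=-\int\varphi\,\mathfrak d_\ell\,\varrho_N$.
\item[(ii)] For all $x\in\T$, $\widehat\EE|\iota_Nw(x)-h(x)|^2\le C\ell^{1/2}$.
\item[(iii)] $\widehat\EE\,\mathfrak d_\ell^2\le C\ell^{-3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (i).} Take as new coordinates $u|_{\T_n}$ and the quantiles $U_I\in(0,1)$, for $I\in\cD_j$ and $n\le j<N$. This triangular change of variables is a diffeomorphism. It sends $\varrho_N$ to the product of $\varrho_n$ and uniform laws. By construction $w\cdot\nabla U_I=0$, so in the new coordinates the vector field is $\sum_{x\in\T_n}w(x)\partial_{u(x)}$. For $x\in\T_n$, the product $w(x)\varrho_n$ depends on $u(x)$ only through two Gaussian kernels. Hence
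\[
\partial_{u(x)}\big(w(x)\varrho_n\big)=w(x)\,\Delta_\ell u(x)\,\varrho_n ,
\]
and (i) is an integration by parts.

\smallskip
\emph{Proof of (ii).} Let $I_n\supset\dots\supset I_N$ be dyadic intervals containing $x$, with $I_j\in\cD_j$ and $I_n=[y,y']$. Then $\iota_Nw(x)=Aw(y)+A'w(y')$. Here $A$ and $A'$ are polynomials with nonnegative coefficients in the variables $\alpha_{I_j},\alpha'_{I_j}$, and each monomial has at most one factor from each level $j$. When all these variables equal $1/2$, $A$ and $A'$ are the weights of linear interpolation. It follows that
\[
|\iota_Nw(x)-\iota_nh(x)|\le\|h\|_\infty(e^\Theta-1),\qquad
\Theta=\sum_J|\log Y_J|+\sum_{j=n}^{N-1}\big(|\log(2\alpha_{I_j})|+|\log(2\alpha'_{I_j})|\big),
\]
where $J$ runs over $I_n$ and its two neighbours. Since $\sum_{j\ge n}2^{-j/4}\le C\ell^{1/4}$, the bound \eqref{eq:hat} and Jensen's inequality with weights proportional to $2^{-j/4}$ give $\Theta\prec\ell^{1/4}$. We conclude using $e^\Theta-1\le\ell^{1/4}\exp(\Theta/\ell^{1/4})$ and $\|\iota_nh-h\|_\infty\le C\ell$.

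\smallskip
\emph{Proof of (iii).} Write $w(x)=h(x)(1+\zeta_x)$ on $\T_n$, where $\zeta_x=(Y_{[x-\ell,x]}Y_{[x,x+\ell]})^{-1}-1$. Summation by parts bounds $|\sum_xh(x)\Delta_\ell u(x)|$ by $\|h''\|_\infty\|u\|_\infty$, which is bounded in $L^2(\widehat\PP)$.

Now condition on $u|_{\T_n}$. The variables $1/Y_I$, $I\in\cD_n$, are then independent. They have mean exactly $1$, since $Y_I$ is the density. So the $\zeta_x$ are centred, and independent at non-neighbouring points. Their conditional variances are at most $C\ell^{1/2}$ by Lemma~\ref{lem:XY}. As $\widehat\EE|\Delta_\ell u(x)|^2\le C/\ell$,
\[
\widehat\EE\Big|\sum_{x\in\T_n}h(x)\,\zeta_x\,\Delta_\ell u(x)\Big|^2\le C\ell^{\frac12}\sum_{x\in\T_n}\widehat\EE|\Delta_\ell u(x)|^2\le C\ell^{-\frac32}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Let $G\in\cA_M$. By shift invariance, the law of $(w,\mathfrak d_\ell,u-u(0))$ given $u(0)=a$ does not depend on $a$. Given $u-u(0)$, the set of $a$ for which $\iota_Nu\in E_M$ has length $2M$. Thus Lemma~\ref{lem:field}(ii)--(iii) gives, for all $x\in\T$,
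\[
\int_{\iota_Nu\in E_M}|\iota_Nw(x)-h(x)|^2\,dQ^{(\sigma)}\le CM\ell^{\frac12},\qquad
\int_{\iota_Nu\in E_M}\mathfrak d_\ell^2\,dQ^{(\sigma)}\le CM\ell^{-\frac32}.
\]
These bounds allow us to apply Lemma~\ref{lem:field}(i), after a cut-off at infinity, to $\varphi=G(V,\iota_Nu)$. Since $w\cdot\nabla\varphi=\langle DG(V,\iota_Nu),\iota_Nw\rangle$, averaging over $V$ yields
\[
\int(D_hG)(V,\iota_Nu)\,dQ^{(\sigma)}=\int\Big(\big\langle DG(V,\iota_Nu),h-\iota_Nw\big\rangle-G(V,\iota_Nu)\,\mathfrak d_\ell\Big)\,dQ^{(\sigma)} .
\]
Apply the Cauchy--Schwarz inequality and let $N\to\infty$. The functions $G(V,\iota_Nu)$ and $DG(V,\iota_Nu)$ converge pointwise and boundedly. They vanish outside the set $\{|u(0)|\le M+\|u-u(0)\|_\infty\}$, which has finite measure. Dominated convergence gives \eqref{eq:reg} for $Q^{(\sigma)}$, uniformly in $\sigma$.
\end{proof}

\appendix
\section{General lemmas and estimates}\label{app}

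\subsection{Gaussian estimates}

\begin{lemma}\label{lem:bridge}
Let $B$ be a Brownian bridge on $[0,\ell]$, with arbitrary endpoints and variance parameter at least $1/2$. Let $\phi\ge0$ satisfy $\int\phi(x,a)\,da\le1$ for all $x$. Then, for $\lambda\ge0$,
\[
\bE\exp\Big(\lambda\int_0^\ell\phi(x,B_x)\,dx\Big)\le\exp\big(4\lambda\sqrt\ell+\lambda^2\ell\big).
\]
\end{lemma}

\begin{proof}
For $0=x_0<\dots<x_{k+1}=\ell$, the density of $(B_{x_1},\dots,B_{x_k})$ is at most $\pi^{-k/2}\sqrt\ell\prod_{i=0}^k(x_{i+1}-x_i)^{-1/2}$. Expand the exponential and integrate over the simplex. With $z=\lambda\sqrt\ell$, this gives the bound
\[
\sum_{k\ge0}\frac{\sqrt\pi\,z^k}{\Gamma(\frac{k+1}2)}\le1+2\sqrt\pi\,ze^{z^2}\le e^{4z+z^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:neg}
Let $k$ be a random element of $L^2(\T\times\R)$ independent of $V$, and let $k'$ be an independent copy. For $p>0$, the variable $Y=\bE\exp(\beta V(k)-\frac{\beta^2}2|k|_2^2)$ satisfies
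\[
\EE Y^{-p}\le\big(\bE\exp(2(1+p)\beta^2\langle k,k'\rangle)\big)^p .
\]
\end{lemma}

\begin{proof}
Let $\mathcal O_\tau$ be the Ornstein--Uhlenbeck operator on $L^2(\PP)$ with correlation $\tau$. Borell's reverse hypercontractive inequality \cite{Bor} states that $\|\mathcal O_\tau H\|_{L^q}\ge\|H\|_{L^r}$ for $H\ge0$, $q<r<1$ and $\tau^2\le(1-r)/(1-q)$. Take $q=-p$, $r=1/2$ and $\tau^{-2}=2(1+p)$. Define $H$ like $Y$, with $\beta/\tau$ in place of $\beta$, so that $\mathcal O_\tau H=Y$. Since $\EE H=1$, H\"older's inequality gives $\|H\|_{L^{1/2}}\ge1/\EE H^2$. Finally, $\EE H^2=\bE\exp(\beta^2\tau^{-2}\langle k,k'\rangle)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:polymer}}

We have $\langle k^\e_u,k^\e_{u'}\rangle=\delta_u(\phi)$ for $\phi=T_\e k^\e_{u'}$, which satisfies the assumption of Lemma~\ref{lem:bridge}. Write $u=a+B$, apply the Cauchy--Schwarz inequality in $B$, and note that $\bP(|a+\bar B|\le M)^{1/2}$ is integrable in $a$. This gives, for all $\lambda,M>0$,
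\begin{equation}\label{eq:second}
\sup_\e\iint_{E_M\times E_M}e^{\lambda\langle k_u^\e,k_{u'}^\e\rangle}\,\m(du)\,\m(du')<\infty .
\end{equation}
So $\mu_V^\e(F)$ is bounded in $L^2(\PP)$ for each confined $F$. By Lemma~\ref{lem:mix}, $\EE[\Phi\,\mu_V^\e(F)]\to\int\Phi F\,dQ^0$. Taking $F=\one_{E_M}$ shows that the first marginal of $\one_{E_M}Q^0$ has a density in $L^2(\PP)$. We can thus disintegrate $Q^0$ with respect to $\PP$, which defines $\mu_V^0$, and $\mu_V^\e(F)\to\mu_V^0(F)$ weakly in $L^2(\PP)$.

Since $\int\EE\Phi_z^2\,\cN_\e(dz)=\EE\Phi^2$, Lemma~\ref{lem:mix} also gives
\[
\EE[\Phi\,\mu_V^\e(F)]=\int\EE[\Phi_z\,\mu_V^0(F)]\,\cN_\e(dz)\le\|\Phi\|_{L^2(\PP)}\|\mu_V^0(F)\|_{L^2(\PP)} .
\]
The norm of $\mu^\e_V(F)$ is therefore at most that of its weak limit, so the convergence is strong. If $F\ge0$ and $\m(F)>0$, Lemma~\ref{lem:neg} and \eqref{eq:second} bound $\EE[1/\mu_V^\e(F)]$ uniformly in $\e$. Positivity follows from Fatou's lemma. \qed

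\subsection{Gradient equations with a bounded potential}

\begin{lemma}\label{lem:classical}
Let $S$ be bounded and $C^1$ on $L^2(\T)$, with a bounded Lipschitz gradient. The semigroup $P_t$ of the equation $\partial_tu=\frac12\partial_x^2u+\frac12DS(u)+\ff+\xi$ is symmetric in $L^2(e^S\m)$. Its form is the closure of $\frac12\int|DG|_2^2\,e^Sd\m$, $G\in\cC$.
\end{lemma}

\begin{proof}
For $S=0$, the Fourier modes are a Brownian motion with drift and independent Ornstein--Uhlenbeck processes, so $\cC$ is a core for the generator $L_0$ in $L^2(\m)$. Since $\int|DG|_2^2\,d\m=-2\int GL_0G\,d\m$, the operator $L=L_0+\frac12\langle DS,D\,\cdot\rangle$ is a perturbation of $L_0$ with relative bound zero. Hence $(\lambda-L)\cC$ is dense for large $\lambda$. On $\cC$, the operator $L$ is symmetric in $L^2(e^S\m)$ with the stated form, so it is essentially self-adjoint.

By Girsanov's theorem, $(P_tG)^2\le e^{Ct}e^{tL_0}(G^2)$. The resolvent $R_\lambda$ of $P_t$ is thus bounded in $L^2(\m)$ for large $\lambda$. It\^o's formula gives $R_\lambda(\lambda-L)G=G$ on $\cC$, so $R_\lambda$ is the resolvent of the closure of $L$.
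\end{proof}

\end{document}
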